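\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{question}{Question}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Last's conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the statement of Last's conjecture is true on $\Z^d$ if and
only if $d\ne2$. For $d\ge3$, the absolutely continuous spectrum survives
every decaying potential with variation in $\ell^p$ if $p<2d/3$, and need
not survive if $p>2d/3$. The borderline case $d=3$, $p=2$ is decided in the
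affirmative.
\end{abstract}
\maketitle

We study the discrete Schr\"odinger operator
\[
H=H_0+v,\qquad (H_0\psi)(n)=\sum_{|m-n|=1}\psi(m),\qquad n\in\Z^d,
\]
with a real potential. For an integer $q\ge1$, put
\[
(\delta^{(q)}v)(n)=\sum_{j=1}^d|v(n+qe_j)-v(n)|.
\]

\begin{question}
Suppose that $v(n)\to0$ as $|n|\to\infty$ and
$\delta^{(q)}v\in\ell^p(\Z^d)$. Is $\sigma_{ac}(H)=[-2d,2d]$?
\end{question}

For $d=1$, $p=2$, this is the conjecture of Last \cite{last}, proved by
Denisov \cite{den}. (It is stated there on the half-line; the line
decouples into two half-lines by a finite rank perturbation.) We extend
Denisov's theorem to every dimension in which it is true.

\begin{main}
Let $q\ge1$ be arbitrary.
\begin{itemize}
\item[(a)] If $d\ge3$, and $p=2$ or $1\le p<2d/3$, the answer is yes.
Moreover, $[-2d,2d]$ is an essential support of the a.c. spectrum.
\item[(b)] If $d\ge2$ and $2d/3<p<\infty$, the answer is no. For a generic
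such $v$, there is no a.c. spectrum in $\{2d-4<|E|<2d\}$.
\end{itemize}
\end{main}

Thus Last's hypotheses, with nothing added, suffice exactly when $d\ne2$.
On $\Z^2$ they allow $\sigma_{ac}(H)=\emptyset$. On $\Z^3$ the answer is yes
precisely for $p\le2$. We do not decide the endpoint $p=2d/3$ for $d\ge4$,
and we do not treat $p\le4/3$ for $d=2$.

There are two sections. The first proves (a). We obtain the scattering
amplitude from an evolution in complex time, and we cancel its divergent
linear term by treating $v$ and $-v$ together. The second proves (b). There
the wave from a point source is collected into thin waveguides, which bring
it back to the source. Two elementary lemmas are placed in the appendix.

In one dimension, Denisov's theorem was extended to periodic backgrounds by
Kaluzhny and Shamis \cite{ksh} and to nondecaying coefficients by Last and
Lukic \cite{ll}. On $\Z^d$, long-range potentials have been treated under
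pointwise decay conditions on their differences \cite{bs,nak}. Our
hypothesis implies no pointwise rate of decay. The exponent $2d/3$
corresponds to differences of average size $|n|^{-3/2}$, the limit of
validity of Dollard's modifiers. In the continuum, the use of the
scattering amplitude at complex energies to bound the entropy is due to
Denisov \cite{den04} and Perelman \cite{per}, again under pointwise
conditions. Safronov \cite{saf} obtained a.c. spectrum under a related
quadratic condition, for almost every coupling constant. We also borrow the
harmonic measure argument of \cite{kil,den} and the idea of looking at both
$\pm v$ (cf.\ \cite{dk}). The closest relative of (b) known to us is the
counterexample of Becker and Yang \cite{by} to Simon's $L^2$ conjecture,
which concerns a different class of potentials. The category argument goes
back to Simon \cite{sim}.

The following notation is used throughout. The vector $\delta_n$ is the unit
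mass at $n$, $\nabla_jf=f(\cdot+e_j)-f$, and
$\langle x\rangle=(1+|x|^2)^{1/2}$. An unmarked norm is that of $\ell^2$.
We write $\rho_f$ for the spectral measure of $f$ and $\rho_f'$ for its
density. The positive constants $C,c$ may change from line to line.

\section{Complex time and $d\ge3$.}

Since $\ell^p\subset\ell^2$ for $p<2$, we may assume that either
$(d,p)=(3,2)$ or $2\le p<2d/3$. Put $\|v\|_*=\|\delta^{(q)}v\|_p$ and
$p^*=dp/(d-p)\le2d$. For decaying $v$,
\begin{equation}\label{hardy}
\|v\|_\infty\le\|v\|_{p^*}\le C\|v\|_*,\qquad
\sum_n v(n)^2\langle n\rangle^{1-d}\le C\|v\|_*^2 .
\end{equation}
The first bound is Sobolev's inequality on the cosets of $q\Z^d$. The second
is Hardy's inequality if $(d,p)=(3,2)$. Otherwise $p^*<2d$, and it follows
from H\"older's inequality. Until Theorem~\ref{th1}, $v$ is finitely
supported and $\|v\|_*$ is small. No constant depends on the support.

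Fix $E_0=2d\cos\theta_0\ne0$ with $-\pi<\theta_0<0$. The equations
\[
2\sum_j\cos\xi_j=z,\qquad \sin\xi_j=\omega_j\sin\xi_1\qquad(\omega_1=1)
\]
define analytic coordinates $(z,\omega_2,\dots,\omega_d)$ near
$\xi=(\theta_0,\dots,\theta_0)$. Let $\omega$ range over a small real
$(d-1)$-dimensional ball $\Omega$ about $(1,\dots,1)$. Let $z=E+iy$ range
over a small upper half-disc about $E_0$. Put
\[
\zeta=\frac1{2i\sin\xi_1},\qquad
\kappa_j=-\zeta\cos\xi_j=\frac i2\,\omega_j\cot\xi_j .
\]
These numbers are purely imaginary for real $z$. At the base point,
$\partial_z\xi_j=-1/(2d\sin\theta_0)>0$. Hence, at that point,
$\partial_y\Re\kappa_j>0$ and
$|\partial_y\Re\zeta|=|\cos\theta_0|\,\partial_y\Re\kappa_j$. After shrinking
the neighborhoods,
\begin{equation}\label{signs}
\Re\kappa_j-|\Re\zeta|\ge cy,\qquad |\Re\zeta|\le Cy .
\end{equation}
Conjugating the free operator, we get a complex diffusion with the real
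drift $\omega$:
\[
\cL=\zeta e^{-i\xi\cdot n}(H_0-z)e^{i\xi\cdot n}
=\sum_j\Bigl(\kappa_j\nabla_j^*\nabla_j
+\frac{\omega_j}2(\nabla_j-\nabla_j^*)\Bigr).
\]
Define the amplitude
\[
A_v(\omega,z)=\sum_ne^{-i\xi\cdot n}\psi(n),\qquad
\psi=\delta_0-v(H-z)^{-1}\delta_0 .
\]

\begin{lemma}\label{amp}
We have $A_v=\lim_{t\to\infty}\sum_n(e^{-t(\cL+\zeta v)}\delta_0)(n)$.
For a.e. $E$ near $E_0$,
\[
\rho_{\delta_0}'(E)\ge c\int_\Omega|A_v(\omega,E+i0)|^2d\omega .
\]
\end{lemma}

\begin{proof}
Since $-\zeta z=2\sum\kappa_j$ and $\|v\|_\infty$ is small, \eqref{signs}
gives $\Re(\zeta(H-z))\ge cy$. Thus
$(H-z)^{-1}=\zeta\int_0^\infty e^{-t\zeta(H-z)}dt$. The function
\[
P(t)=e^{-t(\cL+\zeta v)}\delta_0=e^{-i\xi\cdot n}e^{-t\zeta(H-z)}\delta_0
\]
satisfies $\partial_t\sum P=-\zeta\sum vP$. Integrating, we get the first
claim.

Next, $(H-z)^{-1}\delta_0=(H_0-z)^{-1}\psi$. Taking squared norms gives
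\[
\Im\langle(H-z)^{-1}\delta_0,\delta_0\rangle
=\Im\langle(H_0-z)^{-1}\psi,\psi\rangle .
\]
The vector $\psi$ is supported in a fixed finite set and converges as
$y\to0$ for a.e. $E$. The right side then tends to the integral of
$|\widehat\psi|^2$ over the energy surface against a smooth positive
density. The points $\xi(\omega,E)$ parametrize a piece of that surface.
\end{proof}

We will follow the evolution along the ray $\omega t$, $t\ge1$. Write
\[
x=n-\omega t,\qquad K=\langle x/\sqrt t\rangle,\qquad
\|f\|_{t,k}=t^{d/4}\|K^kf\| .
\]
On the time interval $[T,2T]$, $T=2^j$, we use the norms
\[
[f]_k=T^{d/4}\Bigl(\sup_t\|K^kf\|^2
+\int_T^{2T}\|\nabla(K^kf)\|^2dt\Bigr)^{1/2}.
\]
Multiplication by a bounded function with gradient $O(T^{-1/2})$ is bounded
in these norms. The letter $B$ stands for any quantity $Cy^{-k}$ with $k$
depending only on $d$.

\begin{lemma}\label{split}
Let $0<\gamma<1$, and let $\|v\|_*$ be small depending on $\gamma$. There is
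a set $\Omega'\subset\Omega$ with $|\Omega'|\ge|\Omega|/2$ and the following
property. For $\omega\in\Omega'$ there are a real function $\bar v(t)$ and
nonnegative $\epsilon_j$, $b(t)$, $\mu(t)$ such that
\[
\sum_j\epsilon_j^2\le\gamma,\qquad\int_1^\infty b^2dt\le\gamma,\qquad
\int_T^{2T}\mu\,dt\le\gamma T .
\]
On $[T,2T]$, the potential $V=v-\bar v(t)$ satisfies, for each $\eta>0$,
\begin{gather}
|\langle Vf,f\rangle|\le\eta\|\nabla f\|^2+C_\eta\sum_n
\Bigl(\mu\min\Bigl(\frac{|x|^2}{T^2},1\Bigr)+\frac{1+\mu}T+b^2\Bigr)|f|^2,
\label{form}\\
\int_T^{2T}|\langle Vf,g\rangle|\,dt\le C\epsilon_jT^{-d/2}[f]_d\,[g]_0 .
\label{bil}
\end{gather}
\end{lemma}

\begin{proof}
Let $r_k=2^k\sqrt t$, and let $Q_k$ be the cube of side $2qr_k$ centered at
$\omega t$. Let $v_k$ be the $q\Z^d$-periodic function equal, on each coset,
to the mean of $v$ over the part of that coset in $Q_k$. Put
$g_k=\|\delta^{(q)}v\|_{\ell^p(Q_k)}$. Since $p^*\le2d$, the
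Poincar\'e--Sobolev inequality gives
$\|v-v_k\|_{\ell^{2d}(Q_k)}\le Cg_k$. Hence
$\|v_k-v_{k-1}\|_\infty\le Cr_k^{-1/2}g_k$.

Let $\bar v$ be the mean of $v_0$ over a period. Then $V=V_1+V_2$, where
$V_1=v-v_0$ and $V_2=v_0-\bar v$, and
\begin{equation}\label{tele}
\|V_1\|_{\ell^{2d}(Q_k)}\le C\sum_{l\le k}2^{(k-l)/2}g_l .
\end{equation}
Define
\begin{gather*}
a=\|K^{-d}V_1\|_{2d},\qquad b=\|v_0\|_\infty,\qquad
\epsilon_j^2=\int_T^{2T}(T^{1/2}a^2+b^2)\,dt,\\
\mathcal M=\max_{r_k\le t}(t/r_k)^dg_k^p,\qquad
\mu=\mathcal M^{4/(3p)}+\|v\|_\infty .
\end{gather*}

The inequalities of H\"older and Sobolev give, for any function $U$,
\begin{equation}\label{gn}
\begin{aligned}
|\langle Uf,f\rangle|&\le C\|U\|_{2d}\|\nabla f\|^{1/2}\|f\|^{3/2},\\
|\langle Uf,g\rangle|&\le C\|U\|_{2d}\|f\|\,\|g\|^{1/2}\|\nabla g\|^{1/2}.
\end{aligned}
\end{equation}
The function $V_2$ is periodic with mean zero. It is therefore the
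divergence of a periodic field of size $O(b)$, and
\begin{equation}\label{per}
|\langle V_2f,g\rangle|\le Cb\,(\|\nabla f\|\|g\|+\|f\|\|\nabla g\|).
\end{equation}
Apply the second line of \eqref{gn} to $K^{-d}V_1$ and $K^df$. Together with
\eqref{per} and H\"older's inequality in $t$, this proves \eqref{bil}.

To prove \eqref{form}, take a partition $\sum\chi_k^2=1$ adapted to the
regions $K\sim2^k$, $r_k\le t$, with one last piece supported in
$|x|\ge ct$. Then
$\sum\|\nabla(\chi_kf)\|^2\le C\|\nabla f\|^2+C\|f\|^2/T$. On the last piece
use $|V_1|\le2\|v\|_\infty$. On the others, \eqref{tele} and $d/p\ge3/2$
give
\[
\|V_1\|_{\ell^{2d}(Q_k)}^{4/3}\le C(r_k/t)^2\mathcal M^{4/(3p)} .
\]
Now \eqref{form} follows from the first line of \eqref{gn}, \eqref{per}, and
Young's inequality.

It remains to choose $\Omega'$. Let $\mathbb E$ denote the average over
$(\omega,t)\in\Omega\times[T,2T]$. The point $\omega t$ is distributed with
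density $O(T^{-d})$. Let $\sigma_j$ be the sum of $(\delta^{(q)}v)^p$ over
$cT\le|n|\le CT$, so that $\sum\sigma_j\le C\|v\|_*^p$. By \eqref{tele},
$a\le C\sum2^{-kd}g_k$. Therefore
\[
a^p\le C\sum_nK^{-d-1}(\delta^{(q)}v)^p,\qquad
\mathbb Ea^p\le CT^{-d/2}\bigl(\sigma_j+T^{-1/2}\|v\|_*^p\bigr).
\]
It follows that
\[
\sum_jT^{3/2}\,\mathbb Ea^2\le
C\sum_jT^{3/2-d/p}\bigl(\sigma_j+T^{-1/2}\|v\|_*^p\bigr)^{2/p}
\le C\|v\|_*^2 ,
\]
because either $d/p>3/2$, or $d/p=3/2$ and $p=2$. Also
$\mathbb Eb^2\le CT^{-d}\sum_{|n|\le CT}v^2$. By \eqref{hardy}, we conclude
that $\int_\Omega\sum\epsilon_j^2\,d\omega\le C\|v\|_*^2$.

Finally, fix a small $s_0>0$. If $\|v\|_*$ is small, only cubes with
$r_k\ll t$ can make $\mathcal M>s_0$. By the Hardy--Littlewood maximal
theorem, the probability of $\{\mathcal M>s\}$ is at most $C\sigma_j/s$ for
$s\ge s_0$. Since $4/(3p)<1$,
\[
\sum_j\mathbb E\bigl(\mathcal M^{4/(3p)}\chi_{\mathcal M>s_0}\bigr)
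\le C(s_0)\|v\|_*^p .
\]
Chebyshev's inequality in $\omega$ finishes the proof.
\end{proof}

None of these objects depends on $z$. They also serve for $-v$, with
$-\bar v$ in place of $\bar v$. From now on $\omega\in\Omega'$. Let
$u_0(t)=e^{-(t-1)\cL}\delta_0$, and let $u$ solve
\[
(\partial_t+\cL)u=-\zeta Vu,\qquad u(1)=\delta_0 .
\]
For each $t$, both functions decay superexponentially in $n$.

\begin{lemma}\label{free}
For each fixed $k$, $[u_0]_k\le B$. If $\sum f=0$, $s\ge1$ and $t\ge2s$, then
\[
\|e^{-(t-s)\cL}f\|_{t,2d}\le B(s/t)^{1/2}\|f\|_{s,4d}.
\]
\end{lemma}

\begin{proof}
The convolution kernel of $e^{-t\cL}$ is
\begin{gather*}
G_t(n)=\int_{[-\pi,\pi]^d}e^{i\eta\cdot x-tl(\eta)}\frac{d\eta}{(2\pi)^d},\\
l(\eta)=\sum_j\bigl(2\kappa_j(1-\cos\eta_j)
+i\omega_j(\sin\eta_j-\eta_j)\bigr).
\end{gather*}
Here $\Re l\ge cy|\eta|^2$ and $|\nabla l|\le C|\eta|$. So the derivatives of
$e^{-tl}$ of order $k$ are bounded by
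$B\langle t\rangle^{k/2}e^{-cyt|\eta|^2}$. Integrate by parts; the boundary
terms cancel by periodicity. For $i=0,1$ and any fixed $k$, we obtain
\[
|\nabla^iG_t(n)|\le
B\langle t\rangle^{-(d+i)/2}\bigl\langle x/\langle t\rangle^{1/2}\bigr\rangle^{-k}.
\]
This proves the first claim. Let $m_0$ be a lattice point nearest to
$\omega s$. The gradient bound gives
\[
\|G_{t-s}(\cdot-m)-G_{t-s}(\cdot-m_0)\|_{t,2d}
\le B(s/t)^{1/2}\bigl\langle(m-m_0)/\sqrt s\bigr\rangle^{2d+1}.
\]
Multiply by $|f(m)|$, sum over $m$, and use the Cauchy--Schwarz inequality.
\end{proof}

For a small constant $c_0$, introduce
\[
\phi_\theta(x)=c_0y\bigl(\sqrt{\theta^2+|x|^2}-\theta\bigr),\qquad
S_j=T^{d/4}\|e^{\phi_T}u(T)\|,\quad T=2^j .
\]
In the next lemma, the smallness required of $\gamma$ does not depend
on $y$.

\begin{lemma}\label{energy}
If $\gamma$ is small, then $S_{j+1}\le CS_j$, and $[u]_k\le BS_j$ for each
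fixed $k$. If also $Ty\ge C$, then
\begin{equation}\label{tail}
S_{j+1}\le\tfrac12S_j+C\|u(2T)\|_{2T,0}.
\end{equation}
Any solution of $(\partial_t+\cL)g=-\zeta Vu$ on $[T,2T]$ satisfies
\begin{equation}\label{source}
[g]_k\le B\bigl(\|g(T)\|_{T,k}+\epsilon_jS_j\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be real, with $|\nabla\phi|\le C$ and $|\nabla^2\phi|\le Cy/T$.
On the edge $(n,n+e_j)$, let $h$ be the increment of $\phi$, and write
$f(n+e_j)\overline{f(n)}=\alpha+i\beta$. This edge contributes
\[
\kappa_j\bigl(|\nabla_jf|^2-2\alpha(\cosh h-1)+2i\beta\sinh h\bigr)
+\omega_j(i\beta\cosh h-\alpha\sinh h)
\]
to $\langle e^\phi\cL e^{-\phi}f,f\rangle$. Both $\beta$ and $\alpha-|f|^2$
are bounded by $|f||\nabla_jf|$. Suppose $(\partial_t+\cL)g=F$, and put
$f=e^\phi g$. By \eqref{signs},
\begin{multline}\label{en}
\tfrac12\partial_t\|f\|^2+cy\|\nabla f\|^2\\
\le\sum_n\Bigl(\partial_t\phi+\omega\cdot\nabla\phi
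+\frac Cy|\nabla\phi|^2+\frac CT\Bigr)|f|^2
+\Re\langle e^\phi F,f\rangle ,
\end{multline}
where $\partial_t$ is taken at fixed $n$.

First take $g=u$ and $\phi=\phi_{\theta(t)}(x)$, where $\theta(T)=T$ and
$\theta'=\frac14+C_1\mu$. For small $\gamma$ we have $\theta\le3T/2$. With
$w=\min(|x|^2/T^2,1)$,
\[
\partial_t\phi+\omega\cdot\nabla\phi\le-cc_0y\theta'w,\qquad
|\nabla\phi|^2\le Cc_0^2y^2w .
\]
Since $V$ is real, the last term of \eqref{en} equals
$-(\Re\zeta)\langle Vf,f\rangle$. It thus carries a factor $O(y)$, and we
estimate it by \eqref{form}. Choose $\eta$ and $c_0$ small, then $C_1$
large, all independently of $y$. The terms containing $w$ then have a
nonpositive sum. Gronwall's inequality gives
\[
\sup_t\|e^{\phi_\theta}u\|^2
+y\int_T^{2T}\|\nabla(e^{\phi_\theta}u)\|^2dt\le CT^{-d/2}S_j^2 .
\]
The function $K^ke^{-\phi_\theta}$ is bounded by $B$, and its gradient by
$BT^{-1/2}$. Also, $\phi_\theta$ decreases in $\theta$. The first two claims
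follow.

We have $\phi_{3T/2}-\phi_{2T}\ge cy\min(|x|^2/T,T)$. Suppose $Ty\ge C_2$,
with $C_2$ large. Then the region $y|x|^2\ge C_2T$ contributes at most
$S_j/2$ to $S_{j+1}$. Elsewhere $\phi_{2T}\le C$. This proves \eqref{tail}.

For \eqref{source}, take $e^\phi=\langle x\sqrt{y/T}\rangle^k$. By
\eqref{en} and \eqref{bil},
\[
y[f]_0^2\le C\|g(T)\|_{T,k}^2+C\epsilon_j[u]_{k+d}[f]_0 .
\]
Since $[g]_k\le B[f]_0$, the lemma is proved.
\end{proof}

\begin{lemma}\label{prod}
If $\gamma$ is small, then $\ln|A_vA_{-v}|\le B$. For a fixed $z_0$, and
$\gamma$ small depending on $z_0$, we also have
$|A_vA_{-v}|(\omega,z_0)\ge c$.
\end{lemma}

\begin{proof}
For $T=2^j$, put
\begin{gather*}
m_j=\sum_nu(T,n),\qquad f_j=u(T)-m_ju_0(T),\\
\lambda_j=-\zeta\int_T^{2T}\sum_nVu_0\,dt,\qquad
X_j=\sum_{k<j}2^{(k-j)/2}\epsilon_kS_k .
\end{gather*}
Thus $m_0=1$, $f_0=0$, and
\begin{equation}\label{rx}
X_{j+1}=2^{-1/2}(X_j+\epsilon_jS_j).
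\end{equation}
Let $g(t)=u(t)-e^{-(t-T)\cL}u(T)$. The free evolution preserves sums, so
\[
f_{j+1}-e^{-T\cL}f_j=g(2T)-\Bigl(\sum_n g(2T,n)\Bigr)u_0(2T).
\]
The right side has sum zero. By \eqref{source}, its $\|\cdot\|_{2T,4d}$ norm
is at most $B\epsilon_jS_j$. Lemma~\ref{free} now gives
$\|f_j\|_{T,2d}\le BX_j$. By \eqref{tail},
\begin{equation}\label{rs}
S_{j+1}\le\tfrac12S_j+B(|m_{j+1}|+X_{j+1}),\qquad j\ge j_0,
\end{equation}
where $2^{j_0}\sim C/y$.

Applying \eqref{bil} to $K^df$ and $K^{-d}$, we get
$\int_T^{2T}|\sum Vf|\,dt\le C\epsilon_j[f]_{2d}$. By \eqref{source},
$[u-m_ju_0]_{2d}\le BX_{j+1}$. Since $\partial_t\sum u=-\zeta\sum Vu$,
\begin{equation}\label{rm}
|m_{j+1}-(1+\lambda_j)m_j|\le B\epsilon_jX_{j+1},\qquad
|\lambda_j|\le B\epsilon_j .
\end{equation}

Fix a value $B_0\ge1$ of $B$ in \eqref{rs} and \eqref{rm}, and set
\[
Y_j=\max\bigl(|m_j|^2+X_j^2,\ (S_j/10B_0)^2\bigr).
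\]
Square \eqref{rx} and \eqref{rm}, and absorb the terms
$B\epsilon_jX_j\sqrt{Y_j}$ by Young's inequality. This gives
\[
|m_{j+1}|^2+X_{j+1}^2\le|1+\lambda_j|^2|m_j|^2+\tfrac23X_j^2
+B\epsilon_j^2Y_j\le\Lambda_jY_j,
\]
where $\Lambda_j=1+2\Re\lambda_j+3|\lambda_j|^2+B\epsilon_j^2\ge2/3$. For
$j\ge j_0$, \eqref{rs} gives
\[
\frac{S_{j+1}}{10B_0}\le
\Bigl(\frac12+\frac{\sqrt{2\Lambda_j}}{10}\Bigr)\sqrt{Y_j}
\le\sqrt{\Lambda_jY_j}.
\]
Hence $Y_{j+1}\le\Lambda_jY_j$ for $j\ge j_0$. For $j\le j_0$, the bound
$S_{j+1}\le CS_j$ gives $Y_j\le B$, and $\sum_{k<j_0}|\lambda_k|\le B$.
Therefore, for all $j$,
\begin{equation}\label{Y}
Y_j\le\exp\Bigl(B+2\sum_{k<j}\Re\lambda_k\Bigr).
\end{equation}

When $v$ is replaced by $-v$, both $\lambda_k$ and $\bar v$ change sign. The
scalar factors $\exp(\mp\zeta\int\bar v)$ cancel in the product, so
Lemma~\ref{amp} gives
\[
A_vA_{-v}=\lim_{j\to\infty}m_j(v)\,m_j(-v).
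\]
The upper bound now follows from \eqref{Y}.

At $z_0$, the quantity $B$ is a constant. Put
$\Pi_j=\prod_{k<j}(1+\lambda_k)$. For small $\gamma$, we have
$|\Pi_j|\sim\exp\sum_{k<j}\Re\lambda_k$, and $|\Pi_k/\Pi_j|\le2^{(j-k)/4}$
for $k\le j$. By \eqref{Y}, $S_k\le C|\Pi_k|$. Then \eqref{rm} implies
\[
\sum_j\Bigl|\frac{m_{j+1}}{\Pi_{j+1}}-\frac{m_j}{\Pi_j}\Bigr|
\le C\sum_{k\le j}2^{(k-j)/4}\epsilon_j\epsilon_k\le C\gamma\le\frac12 .
\]
So $|m_j|\ge|\Pi_j|/2$. Multiplying the bounds for $v$ and $-v$ completes
the proof.
\end{proof}

We can now prove part (a).

\begin{theorem}\label{th1}
Let $d\ge3$, and let $p=2$ or $p<2d/3$. If $v(n)\to0$ and
$\delta^{(q)}v\in\ell^p$, then $[-2d,2d]$ is an essential support of the
a.c. spectrum of $H$.
\end{theorem}

\begin{proof}
Take an isosceles triangle in our half-disc whose base $I$ is an interval
about $E_0$. Choose its base angles so small that the function $B=Cy^{-k}$
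from Lemma~\ref{prod} is integrable on the lateral sides with respect to
harmonic measure. Fix $z_0$ inside the triangle, and let $h(E)dE$ be its
harmonic measure on $I$. Then fix $\gamma$.

Suppose first that $v$ is finitely supported and $\|v\|_*$ is small. The
functions $A_{\pm v}(\omega,\cdot)$ are finite combinations of Herglotz
functions with bounded analytic coefficients. So they belong to $H^{1/2}$ of
the triangle, and $\ln|A_{\pm v}(\omega,z_0)|$ is at most its boundary mean.
By Lemma~\ref{prod},
\[
\int_I\ln|A_vA_{-v}|(\omega,E+i0)\,h(E)\,dE\ge-C,\qquad\omega\in\Omega' .
\]
Let $\rho_\pm$ be the spectral measures of $\delta_0$ for $H_0\pm v$. Average
over $\Omega'$, and use Jensen's inequality and Lemma~\ref{amp}. We get
$\int_I(\ln\rho_+'+\ln\rho_-')h\,dE\ge-C$. Since $\rho_-$ is a probability
measure and $h$ is bounded,
\begin{equation}\label{entropy}
\int_I\ln\rho_+'(E)\,h(E)\,dE\ge-C .
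\end{equation}

For a general decaying $v$, put
$v^{[s]}=\operatorname{sgn}(v)\max(|v|-s,0)$. This potential is finitely
supported, and $\|v^{[s]}\|_*\le\|v\|_*$. By dominated convergence,
\begin{equation}\label{trunc}
\|v-v^{[s]}\|_\infty+\|\delta^{(q)}(v-v^{[s]})\|_p\to0,\qquad s\to0 .
\end{equation}
The entropy is upper semicontinuous under weak convergence of measures
\cite[Corollary 5.3]{ks}. Hence \eqref{entropy} holds for all decaying $v$
with small $\|v\|_*$. By \eqref{trunc}, this smallness can always be reached
by a finite rank perturbation. By the Kato--Rosenblum theorem, $I$ lies in
the essential support of the a.c. spectrum of $H$. Since
$E_0\in(-2d,2d)\setminus\{0\}$ was arbitrary and
$\sigma_{ess}(H)=[-2d,2d]$, the theorem follows.
\end{proof}

\section{Waveguides and $p>2d/3$.}

In this section $d\ge2$ and $2d/3<p<\infty$. In particular, $p>(d+2)/3$.
Let $X$ be the Banach space of real decaying potentials with finite norm
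\[
\|v\|_X=\|v\|_\infty+\|\delta^{(q)}v\|_p .
\]
Conjugation by $(-1)^{n_1+\dots+n_d}$ changes the sign of $H_0$. So we may
take $H_0$ to be the multiplier with symbol $\cE(\xi)=-2\sum\cos\xi_j$. Fix a
compact interval $I\subset(-2d,4-2d)$.

We recall the facts needed about $H_0$ (see \cite{sv}). For $E\in I$, the
surface $\cE=E$ is a convex surface about the origin with positive
curvature. For a unit vector $\tau$, let $\xi(\tau,E)$ be its point where
$\nabla\cE=\nu\tau$ with $\nu=\nu(\tau,E)>0$. Write $r=|x|$, $\hat x=x/r$,
and $S(x,E)=\xi(\hat x,E)\cdot x$. Then $\nabla S=\xi(\hat x,E)$. For fixed
$n$, stationary phase gives
\begin{equation}\label{green}
\bigl((H_0-E-i0)^{-1}\delta_n\bigr)(x)
=r^{-(d-1)/2}e^{iS}\bigl(g(\hat x,E)e^{-i\xi\cdot n}+O(r^{-1})\bigr).
\end{equation}
Here $g$ is smooth, nonzero and even in $\hat x$. The bound on the remainder
also holds for its $E$-derivative.

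Our trial functions will be restrictions to $\Z^d$ of functions on $\R^d$.
With $D=-i\nabla$, Taylor's formula reads
\begin{multline}\label{taylor}
e^{-i\phi}H_0e^{i\phi}A=\cE A
+\bigl(\cE'\cdot D-\tfrac i2\operatorname{div}\cE'\bigr)A
+\tfrac12\cE''(D,D)A+\tfrac16\cE'''(D,D,D)A\\
+O\bigl(|\nabla^4A|+|\nabla^2\phi||\nabla A|
+(|\nabla^3\phi|+|\nabla^2\phi|^2)|A|\bigr).
\end{multline}
The symbols are evaluated at $\nabla\phi(x)$, and the remainder is maximized
over the unit ball about $x$.

Errors will be measured as follows. Let $H=H_0+w$, and let
$f=(f_E)_{E\in I}$ be a family of vectors supported in one finite set. Put
\[
\tn f^2=\int_I\rho_{f_E}'(E)\,dE .
\]
By Lemma~\ref{semi} in the appendix, this seminorm vanishes on
$(H-E)\Psi_E$ when $\Psi$ is finitely supported. For any $w$ and $\cR\ge1$,
it satisfies
\begin{align}
\tn f&\le\sum_n\sup_E|f_E(n)|,\label{A}\\
\tn f&\le C\cR^{1/2}\sup_E\bigl(\|f_E\|+\cR^{-1}\|\partial_Ef_E\|\bigr).
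\label{B}
\end{align}
We aim to construct a small $w$ and a finitely supported $\Psi$ with
$(H-E)\Psi\approx(1+e^{i\Theta(E)})\delta_n$. This will force
$\rho'_{\delta_n}$ to be small.

We start with a WKB construction of a classical type. Let $\gamma(s)$ be a
curve parametrized by arc length, and let $\tau=\gamma'$. Near the curve
write $x=\gamma(s)+y$ with $y\perp\tau$, using a parallel normal frame. Let
$\ell(s)$ be a large width and $Y=y/\ell$. Let $W(s)$ be real. Assume that,
on an arc of length $O(\cR)$,
\begin{equation}\label{slow}
\ell^2\le\cR\le C\ell^3,\qquad
|\partial_s^{k+1}\ln\ell|\le\frac{C_k}{\cR^{k+1}},\qquad
|\partial_s^k\tau'|+|\partial_s^kW|\le\frac{C_k}{\ell^3\cR^k}.
\end{equation}

\begin{lemma}\label{guide}
For $w=\ell^{-4}|y|^2+W(s)$ there is a function
\[
\Psi=\nu^{-1/2}\ell^{-(d-1)/2}e^{i\Theta(s)+i\xi\cdot y}
(\varphi_0+\varphi_1)(s,Y),\qquad\xi=\xi(\tau(s),E),
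\]
such that, for $|Y|\le\ell^{1/2}$,
\begin{equation}\label{gerr}
|(H-E)\Psi|\le C\ell^2\cR^{-2}\,\ell^{-(d-1)/2}e^{-c|Y|^2}.
\end{equation}
Here $\varphi_0$ is a positive normalized Gaussian,
$|\varphi_1|\le C\ell^2\cR^{-1}e^{-c|Y|^2}$, and
\begin{equation}\label{phase}
\Theta'=\xi\cdot\tau-\nu^{-1}(\ell^{-2}\mu_2+\ell^{-3}\mu_3+W).
\end{equation}
The coefficients $\mu_2,\mu_3$ are smooth real functions of
$(\tau,\ell^3\tau',E)$, and $\mu_3=0$ where $\tau'=0$. After the oscillating
factor is removed, \eqref{gerr} also holds for the $E$-derivative. Reversing
the orientation conjugates $\Psi$, up to a constant phase.
\end{lemma}

\begin{proof}
Put $\lambda=\Theta'-\xi\cdot\tau=O(\ell^{-2})$ and
$\phi=\Theta+\xi\cdot y$. In tubular coordinates,
\[
\nabla\phi=\xi+\frac{\lambda+\xi'\cdot y}{1-\tau'\cdot y}\,\tau .
\]
Apply \eqref{taylor} to $A=\nu^{-1/2}\ell^{-(d-1)/2}\varphi(s,Y)$. Each
$y$-derivative contributes $\ell^{-1}$, and each $s$-derivative contributes
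$\cR^{-1}$. By \eqref{slow}, both $\ell^{-4}$ and $(\ell\cR)^{-1}$ are
$O(\ell^2\cR^{-2})$. Modulo terms of this size, with coefficients of
polynomial growth in $Y$, the operator $H-E$ acts on $\varphi$ as
\[
\ell^{-2}(P_2-\mu_2)+\ell^{-3}(P_3-\mu_3)+\nu\widetilde D_s .
\]
Here, with $\beta=\ell^3\xi'$,
\begin{align*}
P_2&=\tfrac12\cE''(D_Y,D_Y)+|Y|^2+\nu\beta\cdot Y,\\
P_3&=\tfrac16\cE'''(D_Y,D_Y,D_Y)
+\tfrac12\bigl\{\beta\cdot Y-\mu_2/\nu,\ \cE''(\tau,D_Y)\bigr\},\\
\widetilde D_s&=D_s+i\frac{\ell'}\ell
\Bigl(Y\cdot\nabla_Y+\frac{d-1}2\Bigr).
\end{align*}
The braces denote the anticommutator, and the symbols are evaluated
at $\xi$.

By positivity of the curvature, $P_2$ is a shifted harmonic oscillator. Let
$\mu_2$ and $\varphi_0$ be its ground energy and ground state. Put
$\mu_3=\langle P_3\varphi_0,\varphi_0\rangle$. This number is real, and it
vanishes by parity if $\beta=0$. Since $\varphi_0$ is real and normalized,
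$\widetilde D_s\varphi_0\perp\varphi_0$. We may therefore define
$\varphi_1\perp\varphi_0$ by
\[
(P_2-\mu_2)\varphi_1
=-\bigl(\ell^{-1}(P_3-\mu_3)+\ell^2\nu\widetilde D_s\bigr)\varphi_0 .
\]
It is $\varphi_0$ times a polynomial with coefficients $O(\ell^2/\cR)$. All
remaining terms obey \eqref{gerr}. Every step is smooth in $E$ and is
compatible with conjugation, because $\xi(-\tau,E)=-\xi(\tau,E)$.
\end{proof}

Given a slowly varying $\varrho(s)$, we cut $\Psi$ off smoothly in
$\varrho\le|Y|\le2\varrho$, and $w$ in $4\varrho\le|Y|\le8\varrho$. We call
the resulting potential a \emph{guide}, and the resulting function its
\emph{mode}. On an arc of length $O(\cR)$, the mode satisfies
\begin{equation}\label{mode}
\cR^{1/2}\|(H-E)\Psi\|\le
C\bigl(\ell^2/\cR+\cR\ell^{-2}e^{-c\varrho^2}\bigr).
\end{equation}
In our applications $\partial_E\Theta=O(\cR)$. By \eqref{B}, the right side
of \eqref{mode} then also bounds the seminorm of the error.

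The next lemma sends almost all of the outgoing wave into finitely many
straight guides.

\begin{lemma}\label{capture}
Let $F\subset\Z^d$ be finite and $\eta>0$. There are a radius $R$, a finite
set of directions $\mathcal T=-\mathcal T$, and a potential $w$ with
$\|w\|_X<\eta$, having the following properties.
\begin{itemize}
\item[(i)] For $r\ge2R$, $w$ consists of disjoint guides along the rays
$\R_+\tau$, $\tau\in\mathcal T$. They have $W=0$,
$\ell=\mathrm{const}\cdot s^{1/3}$, and $\varrho=\mathrm{const}+\ln(1+s/R)$.
\item[(ii)] For $n\in F$ there is a function $\Phi_n$ equal, for $r\ge2R$, to
\begin{equation}\label{sum}
\sum_{\tau\in\mathcal T}b_\tau(E)e^{-i\xi(\tau,E)\cdot n}\Psi_\tau .
\end{equation}
Here $\Psi_\tau$ are the modes of the guides, and the functions
$b_\tau=b_{-\tau}$ are smooth, nonzero and independent of $n$. For all large
$r_0$,
\[
\tn{\chi_{r<r_0}(H-E)\Phi_n-\delta_n}<\eta ,
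\]
whatever operator is used to define the seminorm.
\end{itemize}
\end{lemma}

\begin{proof}
Divide the sphere into the $2d$ regions in which one coordinate dominates.
In each region, let $\alpha(\hat x)\in(-1,1)^{d-1}$ consist of the ratios of
the other coordinates to the dominant one. Take a smooth even function
$0\le\chi\le1$ on the sphere that vanishes near the boundaries of the
regions and has small $\|1-\chi\|_{L^2}$. Let $\chi_1$ be another such
cutoff, equal to $1$ near $\operatorname{supp}\chi$.

We choose, in this order, $\chi$, a large $M$, a small $t_0$, and a large
$N$. Put
\[
R=N^2,\qquad t=r/R,\qquad\ell=\frac NMf(t),\qquad
\varrho=\sqrt M+\ln(1+t).
\]
Here $f$ is a fixed smooth positive function with $f=t$ for $t\le1$ and
$f=t^{1/3}$ for $t\ge3/2$. Let $\Delta(x)$ be the distance from $x$ to the
nearest ray with $N\alpha\in\Z^{d-1}$. Let $\mathcal T$ consist of the
directions of those rays on which $\chi>0$.

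\emph{The potential.} Fix a smooth nondecreasing function $U$, with
$U(s)=s^2$ for $0\le s\le c_1$ and $U$ constant for $s\ge2c_1$. The constant
$c_1$ is small and depends only on $d$. Fix a smooth $\vartheta$ that rises
from $0$ to $1$ on $[1,2]$. For $t\le2$, consider
\begin{equation}\label{w}
\chi_1(\hat x)\,\vartheta(t/t_0)\,\ell^{-4}(r/N)^2\,U(N\Delta/r).
\end{equation}
For $t\ge1/2$, consider also the guides along the rays of $\mathcal T$. They
are disjoint when $M$ is large, since $\varrho\ell\le CM^{-1/2}r/N$. On the
supports of their modes, they agree with \eqref{w} up to $O(N^{-4})$. Define
$w$ by passing from \eqref{w} to the guides with a smooth cutoff in
$1\le t\le2$.

With constants depending on $\chi,M,t_0$, we have $|w|\le CN^{-2}$, and
$|\nabla w|\le CN^{-3}$ for $t\le2$. There are $O(N^{d-1})$ guides. Hence
\begin{equation}\label{cost}
\|\nabla w\|_p^p\le CN^{2d-3p}
+CN^{d-1}\int_R^\infty\ell^{d-1-3p}\varrho^Cdr\le CN^{2d-3p}.
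\end{equation}
The integral converges because $p>(d+2)/3$. Since $p>2d/3$, we have
$\|w\|_X\to0$ as $N\to\infty$.

\emph{The region $t_0/4\le t\le1$.} Put $\sigma=N\alpha$. Near
$\operatorname{supp}\chi$,
\[
w=N^{-2}t^{-2}\vartheta(t/t_0)M^4U(|\sigma|)+O(N^{-3}).
\]
Here $|\sigma|$ is the distance to $\Z^{d-1}$ in the spherical metric frozen
at $\hat x$. Define the positive definite quadratic form
\[
Q(k)=\tfrac12\cE''\Bigl(r\sum k_j\nabla\alpha_j,\ r\sum k_j\nabla\alpha_j\Bigr).
\]
With $\hat x$ and $E$ as parameters, solve on the torus
$\sigma\in\R^{d-1}/\Z^{d-1}$ the equation
\begin{equation}\label{cell}
i\nu\partial_tu=t^{-2}\bigl(Q(D_\sigma)
+\vartheta(t/t_0)M^4U(|\sigma|)\bigr)u,\qquad u=1\ \text{ for }t\le t_0 .
\end{equation}
The solution is smooth in all variables and does not depend on $N$. Set
\[
\Phi_n^0=r^{-(d-1)/2}e^{iS}\chi\,g\,e^{-i\xi\cdot n}\,u(t,N\alpha;\hat x,E).
\]
For $\phi=S$, the transport operator in \eqref{taylor} is
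$-i\nu(\partial_r+\frac{d-1}{2r})$. By \eqref{cell}, the terms of relative
order $N^{-2}$ cancel. So $e^{-iS}(H-E)\Phi_n^0$ and its $E$-derivative are
$O(N^{-3}R^{-(d-1)/2})$. By \eqref{B}, this error has seminorm $O(N^{-1})$.

\emph{Matching with the free wave.} For $t\le t_0/4$, let $\Phi_n$ be the
Green function \eqref{green}. Pass from it to $\Phi_n^0$ by a smooth cutoff
in $t_0/4\le t\le t_0/2$. The commutator of $H_0$ with this cutoff has norm
$O(1/(t_0R))$. By \eqref{green} and \eqref{B}, the new error has seminorm at
most $C\|1-\chi\|_{L^2}+o(1)$ as $N\to\infty$. Here $C$ is independent of
our parameters.

\emph{Matching with the modes.} The operator in parentheses in \eqref{cell}
has a simple lowest eigenvalue and a positive ground state. For fixed $M$,
the gap above this eigenvalue is bounded below, by compactness. In the
variable $t/t_0\in[1,2]$, equation \eqref{cell} has the large factor
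$t_0^{-1}$. The adiabatic theorem \cite{kato} therefore applies. For
$t\ge2t_0$, the function $u$ equals the normalized ground state times its
dynamical phase, with an $L^2$ error that tends to zero as $t_0\to0$. The
convergence is uniform in $t,\hat x,E$.

The well $U(|\sigma|)$ is exactly quadratic near its only zero. So, for
$\vartheta=1$, the ground state and ground energy differ from those of the
corresponding oscillator by $O(M^{-\infty})$ (see \cite{hs}). After
rescaling, that oscillator is $M^2P_2$ with $\beta=0$. For $1/2\le t\le1$,
it produces the Gaussian $\varphi_0(Y)$ and the phase $M^2\mu_2/(\nu t)$.
This agrees with \eqref{phase}. In the same region,
\[
S-\xi(\tau,E)\cdot x=O(M^{-2}|Y|^2),\qquad
\varphi_1=O(M^{-2}e^{-c|Y|^2}).
\]
Thus we can take
\[
b_\tau=N^{-(d-1)/2}\chi(\tau)\tilde g(\tau,E),
\]
where $\tilde g$ is smooth, even in $\tau$, independent of $N$, and
$|\tilde g|\sim1$. Let $\Phi_n^1$ be the sum \eqref{sum}. Replacing lattice
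sums by averages over $(t,\hat x,\sigma)$, we obtain, uniformly in $E$,
\[
\limsup_{t_0\to0}\ \limsup_{N\to\infty}\
R^{-1/2}\|\Phi_n^0-\Phi_n^1\|_{\ell^2(1/2\le t\le1)}\le CM^{-2}.
\]
The same bound holds for $R^{-1}\partial_E(\Phi_n^0-\Phi_n^1)$, since only
the derivative of $e^{iS}$ survives as $N\to\infty$. Pass from $\Phi_n^0$ to
$\Phi_n^1$ by a smooth cutoff in $1/2\le t\le1$. By \eqref{B}, the commutator
error has seminorm at most $CM^{-2}$ for small $t_0$ and large $N$.

\emph{The guides.} On a dyadic annulus $r\sim\cR\ge R/2$, the conditions
\eqref{slow} hold with uniform constants. The errors of different modes have
disjoint supports, and $\sum|b_\tau|^2\le C$. By \eqref{mode} and \eqref{B},
their total seminorm is at most
\[
C\sum_{t=2^k\ge1/2}\bigl(M^{-2}t^{-1/3}+M^2t^{1/3}e^{-c\varrho^2}\bigr)
+O(N^{-1})\le CM^{-2}+O(N^{-1}).
\]
All errors were estimated by \eqref{B}, which holds for every operator. This
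proves the lemma.
\end{proof}

Next we connect opposite guides by loops. The loops must give nearly the
same phase delay at all energies in $I$ simultaneously.

\begin{lemma}\label{trap}
Let $F\subset\Z^d$ be finite and $\varepsilon>0$. There is a finitely
supported $w$ with $\|w\|_X<\varepsilon$ such that, for $H_0+w$,
\[
|\{E\in I:\rho'_{\delta_n}(E)>\varepsilon\}|<\varepsilon,\qquad n\in F .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{capture} with a small $\eta$, and fix everything it
provides. Choose one direction $\tau$ from each opposite pair in
$\mathcal T$. We need a smooth embedded closed curve $\Gamma$ with three
properties:
\begin{itemize}
\item for each chosen $\tau$, it contains a straight segment with direction
$\tau$, midpoint $x_\tau$, and a common length $2h$;
\item it contains a separate circular arc parallel to the $(x_1,x_2)$-plane,
whose tangent sweeps an open interval of directions;
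\item away from the origin, the translates $\Gamma-x_\tau$ are disjoint if
$d\ge3$, and meet only transversally if $d=2$.
\end{itemize}
For $d\ge3$, place short segments and a short arc generically, and join them
by generic arcs. An intersection of two translates imposes $d$ equations on
two unknowns, so only the one at the origin remains.

For $d=2$, flatten the unit circle slightly near the points where its
tangent is one of the chosen $\tau$. A chord joining points with parallel
tangents then has length close to $0$ or to $2$. The distances
$|x_\tau-x_{\tau'}|$ stay away from both values. Hence the translates are
never tangent.

Let $L$ be large. Replace the pair of guides in directions $\pm\tau$ by one
guide along $L(\Gamma-x_\tau)$, keeping $w$ unchanged for $r\le c_2L$. Here
$c_2$ is so small that only the straight segments meet $\{r\le2c_2L\}$. Let
$\ell_L=\mathrm{const}\cdot L^{1/3}$ be the width of the original guides at
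$s=L$. Give the loop the constant width $\ell_L$, except on its segment
through the origin. There take $\ell=\ell_Lf_0(r/L)$, where $f_0$ is smooth
and positive on $(0,h]$, and
\begin{equation}\label{balance}
f_0(s)=s^{1/3}\ \text{ for }s\le2c_2,\qquad f_0=1\ \text{ near }h,\qquad
\int_0^hf_0^{-2}ds=h .
\end{equation}
Such a function exists when $c_2$ is small. Continue $\varrho$ as a slowly
varying function of size $\ln L$. On the circular arc add
$W=L^{-1}W_\tau(s/L)$, where $W_\tau\in C_c^\infty$ will be independent
of $L$.

The conditions \eqref{slow} hold on the new parts with $\cR=L$. These parts
contribute $O(L^{1+(d-1)/3-p}\ln^CL)=o(1)$ to $\|\nabla w\|_p^p$, and $o(1)$
to $\|w\|_\infty$. So $\|w\|_X<2\eta$ for large $L$.

Let $\Psi^\tau$ be the mode of the loop that starts as $\Psi_\tau$. It
returns along the ray $-\R_+\tau$ as $Z_\tau\overline{\Psi_{-\tau}}$. By
\eqref{phase} and \eqref{balance},
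\[
Z_\tau=\exp i\Bigl(\Theta_L(E)+\theta_\tau(E)
-\int_\Gamma\frac{W_\tau}{\nu}\,ds\Bigr).
\]
Here $\Theta_L$ is the integral of \eqref{phase} over $L\Gamma$ with
$\ell=\ell_L$ and $W=0$. It is the same for all loops. The real smooth
function $\theta_\tau$ accounts for the region $r\le2R$ and does not depend
on $L$. Put $Z=e^{i\Theta_L}$. By Lemma~\ref{dense}, for any $\eta'>0$ we can
choose the $W_\tau$ so that
\begin{equation}\label{match}
|b_\tau Z_\tau-Z\overline{b_\tau}|<\eta'\qquad\text{on }I,\text{ for all }L .
\end{equation}

For $n\in F$, take $\Phi_n+Z\overline{\Phi_n}$ in the central region. On
each loop take
\[
b_\tau e^{-i\xi(\tau,E)\cdot n}\Psi^\tau
+Z\,\overline{b_\tau e^{-i\xi(\tau,E)\cdot n}\Psi^\tau}.
\]
The two definitions coincide along $\R_+\tau$. Along $-\R_+\tau$, their
coefficients of $\Psi_{-\tau}$ and $\overline{\Psi_{-\tau}}$ differ by less
than $\eta'$, by \eqref{match}. Join them by a cutoff in
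$c_2L/2\le r\le c_2L$, and call the result $\Psi$. It is finitely supported.

There are three new errors. By \eqref{B}, the cutoff contributes
$O(|\mathcal T|\eta')$. By \eqref{mode}, the loops contribute $O(L^{-1/3})$.
For $d=2$ there are also finitely many crossings. At each crossing, a mode of
size $O(\ell_L^{-1/2})$ meets a foreign potential of size
$O(\ell_L^{-2}\ln^2L)$ on $O(\ell_L^2\ln^2L)$ sites. By \eqref{A}, this
contributes $o(1)$.

Take $\eta'$ small and then $L$ large. We get
$\tn{(H-E)\Psi-(1+Z)\delta_n}\le3\eta$. Since $\tn{(H-E)\Psi}=0$,
\[
\int_I|1+Z(E)|^2\rho'_{\delta_n}(E)\,dE\le9\eta^2 .
\]
Finally, $\partial_E(\xi\cdot\tau)=1/\nu$. So
$\partial_E\Theta_L=L\int_\Gamma\nu^{-1}ds+O(L^{1/3})$. For large $L$, the
set $\{E\in I:|1+Z|^2<\eta\}$ thus has measure at most $C\sqrt\eta$, where
$C$ depends only on $I$ and $d$. On the rest of $I$, the integral of
$\rho'_{\delta_n}$ is at most $9\eta$. Taking $\eta$ small proves the lemma.
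\end{proof}

Part (b) now follows by a category argument.

\begin{theorem}\label{th2}
Let $d\ge2$ and $2d/3<p<\infty$. For a dense $G_\delta$ set of $v\in X$, the
operator $H_0+v$ has no a.c. spectrum in $\{2d-4<|E|<2d\}$. For $d=2$, it
has no a.c. spectrum at all.
\end{theorem}

\begin{proof}
Consider
\[
J_n(v)=\int_I\min(\rho'_{\delta_n},1)\,dE
=\inf_\phi\Bigl(\int\phi\,d\rho_{\delta_n}+\int_I(1-\phi)\,dE\Bigr),
\]
where the infimum is over continuous $\phi:\R\to[0,1]$. The second formula
shows that $J_n$ is upper semicontinuous on $X$. So the set $\{J_n<1/k\}$ is
open. We show that it is dense.

By \eqref{trunc}, which holds for every finite $p$, it is enough to
approximate a finitely supported $v$. Take $w$ from Lemma~\ref{trap} with
$F=\{n\}\cup\operatorname{supp}v$. Let $\rho$ refer to $H_0+v+w$, and
$\tilde\rho$ to $H_0+w$. The resolvent identity gives
\[
(H_0+v+w-z)^{-1}\delta_n=(H_0+w-z)^{-1}\psi,\qquad
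\psi=\delta_n-v(H_0+v+w-z)^{-1}\delta_n .
\]
Take norms, multiply by $(\Im z)^{1/2}$, and let $z\to E+i0$. For a.e. $E$,
\[
\rho'_{\delta_n}(E)^{1/2}\le
\sum_{m\in F}|\psi(m,E+i0)|\,\tilde\rho'_{\delta_m}(E)^{1/2}.
\]
By the weak-type estimate for Stieltjes transforms, the functions
$\psi(m,\cdot+i0)$ are bounded in weak $L^1(I)$, uniformly in $w$. Hence
$\rho'_{\delta_n}\to0$ in measure on $I$ as $\varepsilon\to0$. So
$J_n(v+w)\to0$, while $\|w\|_X\to0$.

Apply Baire's theorem over all $n$, all $k$, and a sequence of intervals
exhausting $(-2d,4-2d)$. The operator $H_0-v$ is unitarily equivalent to
$-(H_0+v)$, which takes care of $(2d-4,2d)$. For $d=2$, these two intervals
cover the essential spectrum up to three points.
\end{proof}

\section{Appendix}

Here we prove the two lemmas quoted in Section 2.

\begin{lemma}\label{semi}
Let $H=H_0+w$ with $w$ bounded. The quantity $\tn\cdot$ is a seminorm, and it
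satisfies \eqref{A} and \eqref{B}. If all $\Psi_E$ are supported in one
finite set, then $\tn{(H-E)\Psi}=0$.
\end{lemma}

\begin{proof}
Consider the matrix formed by the densities of the complex spectral measures
of the pairs $\delta_n,\delta_m$. For a.e. $E$ it is nonnegative, and its
columns solve $H\psi=E\psi$. Its quadratic form on finitely supported
vectors is $f\mapsto\rho_f'(E)$. This gives the seminorm property and the
last assertion.

For a fixed vector, $\int\rho_f'\,dE\le\|f\|^2$. Expanding $f_E$ in the
basis $\delta_n$, we get \eqref{A}. For \eqref{B}, split $I$ into $O(\cR)$
intervals of length at most $1/\cR$. On such an interval $[E_1,E_2]$, write
$f_E=f_{E_1}+\int_{E_1}^E\partial_sf_s\,ds$. By Minkowski's inequality,
\[
\Bigl(\int_{E_1}^{E_2}\rho'_{f_E}(E)\,dE\Bigr)^{1/2}
\le\|f_{E_1}\|+\int_{E_1}^{E_2}\|\partial_sf_s\|\,ds .
\]
Square and sum over the intervals.
\end{proof}

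\begin{lemma}\label{dense}
Let $\tau_\alpha=(\cos\alpha,\sin\alpha,0,\dots,0)$, and let $J$ be an open
interval. The functions
\[
E\mapsto\int_J\frac{W(\alpha)}{\nu(\tau_\alpha,E)}\,d\alpha,\qquad
W\in C_c^\infty(J;\R),
\]
are dense in $C(I;\R)$.
\end{lemma}

\begin{proof}
At the point $\xi(\tau_\alpha,E)$ we have $\xi_j=0$ for $j\ge3$, and
\begin{gather*}
2\sin\xi_1=\nu\cos\alpha,\qquad2\sin\xi_2=\nu\sin\alpha,\\
\cos\xi_1+\cos\xi_2=a,\qquad a=2-d-E/2\in(0,2).
\end{gather*}
Eliminating $\xi_1$ and $\xi_2$, we find
\[
\frac2\nu=\frac{G(b\cos^22\alpha)}{\sqrt{4-a^2}},\qquad
b=\frac4{a^2}-1,\qquad G(s)=\sqrt{1+\sqrt{1+s}} .
\]
For small $s\ge0$,
$\sqrt2\,G(s)=\sqrt{1+i\sqrt s}+\sqrt{1-i\sqrt s}$. So no Taylor coefficient
of $G$ at zero vanishes.

Suppose that a measure on $I$ annihilates our functions. Then it annihilates
$1/\nu(\tau_\alpha,\cdot)$ for $\alpha\in J$, and by analyticity for all
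real $\alpha$. Expanding near $\alpha=\pi/4$, we see that it annihilates
$(4-a^2)^{-1/2}b^k$ for every $k\ge0$. Since $b$ is strictly monotone in
$E$, the Weierstrass theorem shows that the measure is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{by} S. Becker, M. Yang, Lenses make many points: pure point spectrum
disproves Simon's $L^2$ conjecture, arXiv:2610.31637.

\bibitem{bs} A. Boutet de Monvel, J. Sahbani, On the spectral properties of
discrete Schr\"odinger operators: the multi-dimensional case, Rev. Math.
Phys. 11 (1999).

\bibitem{dk} D. Damanik, R. Killip, Half-line Schr\"odinger operators with no
bound states, Acta Math. 193 (2004).

\bibitem{den04} S. A. Denisov, Absolutely continuous spectrum of
multidimensional Schr\"odinger operator, Int. Math. Res. Not. (2004).

\bibitem{den} S. A. Denisov, On a conjecture by Y. Last, J. Approx. Theory
158 (2009).

\bibitem{hs} B. Helffer, J. Sj\"ostrand, Multiple wells in the semi-classical
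limit I, Comm. Partial Differential Equations 9 (1984).

\bibitem{ksh} U. Kaluzhny, M. Shamis, Preservation of absolutely continuous
spectrum of periodic Jacobi operators under perturbations of square-summable
variation, Constr. Approx. 35 (2012).

\bibitem{kato} T. Kato, On the adiabatic theorem of quantum mechanics,
J. Phys. Soc. Japan 5 (1950).

\bibitem{kil} R. Killip, Perturbations of one-dimensional Schr\"odinger
operators preserving the absolutely continuous spectrum, Int. Math. Res.
Not. (2002).

\bibitem{ks} R. Killip, B. Simon, Sum rules for Jacobi matrices and their
applications to spectral theory, Ann. of Math. 158 (2003).

\bibitem{last} Y. Last, Destruction of absolutely continuous spectrum by
perturbation potentials of bounded variation, Comm. Math. Phys. 274 (2007).

\bibitem{ll} Y. Last, M. Lukic, $\ell^2$ bounded variation and absolutely
continuous spectrum of Jacobi matrices, Comm. Math. Phys. 359 (2018).

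\bibitem{nak} S. Nakamura, Modified wave operators for discrete Schr\"odinger
operators with long-range perturbations, J. Math. Phys. 55 (2014).

\bibitem{per} G. Perelman, Stability of the absolutely continuous spectrum
for multidimensional Schr\"odinger operators, Int. Math. Res. Not. (2005).

\bibitem{saf} O. Safronov, Absolutely continuous spectrum of a typical
Schr\"odinger operator with a slowly decaying potential, Proc. Amer. Math.
Soc. 142 (2014).

\bibitem{sv} W. Shaban, B. Vainberg, Radiation conditions for the difference
Schr\"odinger operators, Appl. Anal. 80 (2001).

\bibitem{sim} B. Simon, Operators with singular continuous spectrum: I.
General operators, Ann. of Math. 141 (1995).

\end{thebibliography}

\end{document}
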